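\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}

\title{Weighted Index and Generic Multiplicity of Min-Max Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the index and intersection bound for geodesics achieving the $p$-width of a closed surface holds with multiplicities counted, and that the terms due to multiplicity can be of order $p$. Every metric with an elliptic closed geodesic is a $C^\infty$ limit of metrics in which one geodesic must occur with multiplicity at least $c\sqrt p$, for a set of $p$ of positive upper density. This order is the largest possible.

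For a $C^\infty$-generic metric we obtain a dichotomy. If there is no elliptic closed geodesic, all widths have multiplicity one. If there is one, the multiplicities exceed any prescribed $o(\sqrt p)$ bound infinitely often.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The $p$-widths $\omega_p(g)$ of a closed Riemannian manifold $(M^{n+1},g)$ are the min-max values of area over $p$-parameter sweepouts by mod $2$ cycles. Suppose $3\le n+1\le7$. Then $\omega_p(g)$ is the area of a minimal hypersurface of index at most $p$ \cite{MN}. For a generic metric this hypersurface has multiplicity one, and a weighted index bound for all metrics follows \cite{Zhou}.

From now on $M$ is a closed connected surface, and \emph{geodesic} means primitive closed geodesic unless we speak of arcs or orbits. A \emph{configuration} is a finite sum $\Gamma=\sum_jm_j\gamma_j$ of distinct geodesics with positive integer multiplicities. It \emph{achieves} $\omega_p(g)$ if
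\[
\omega_p(g)=\length_g(\Gamma):=\sum_jm_j\length_g(\gamma_j).
\]
Chodosh--Mantoulidis \cite{CM} proved that every width is achieved by a configuration, and asked how its index and its intersections are related to $p$. Write $\mathrm{ord}(v)$ for the number of branches of $\bigcup_j\gamma_j$ through $v$. Marx-Kuo--Sarnataro--Stryker showed that $\Gamma$ can be chosen so that
\begin{equation}\label{eq:old}
I_0(\Gamma):=\sum_j\ind(\gamma_j)+\sum_{v}\binom{\mathrm{ord}(v)}2\le p .
\end{equation}
They bounded the two sums separately in \cite{MSS1}, and together in \cite{MSS2}.

The multiplicities do not appear in \eqref{eq:old}, and they need not equal one. Aiex \cite{Aiex} found multiplicity two on ellipsoids. For each $p$, \cite{MSS1} gives an open set of long convex spheres, depending on $p$, on which $\omega_l$ has multiplicity $l$ for $l\le p$. In the other direction, Lima \cite{Lima} proved multiplicity one for $\omega_1$ in negative curvature. We study two questions.
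\begin{enumerate}
\item Does \eqref{eq:old} hold with multiplicities counted? This is asked in \cite{MSS1}.
\item For a fixed generic metric, how large are the multiplicities as $p\to\infty$, and how far is \eqref{eq:old} from an equality?
\end{enumerate}

\subsection{Main results}
A geodesic is \emph{elliptic} if the trace of its linear Poincar\'e map lies in $(-2,2)$, and \emph{hyperbolic} if the trace lies outside $[-2,2]$. Since $\omega_p(g)=O(\sqrt p)$, all multiplicities are $O(\sqrt p)$. Our principal result is that one elliptic geodesic suffices to reach this order after a small perturbation.

\begin{theorem}\label{thm:elliptic}
Suppose $g_0$ has an elliptic geodesic. Every $C^\infty$-neighborhood of $g_0$ contains a metric $g$ for which there are a self-intersecting elliptic geodesic $\gamma$, a constant $c>0$, and a set $\mathcal P\subset\N$ of positive upper density with the following property. For $p\in\mathcal P$, every configuration achieving $\omega_p(g)$ contains $\gamma$ with multiplicity at least $c\sqrt p$.

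For each $p\in\mathcal P$, this property persists for the continuation of $\gamma$ in a $C^2$-neighborhood of $g$.
\end{theorem}

Next we answer Question (1). Give each branch of $\gamma_j$ the weight $m_j$. Let $X(\Gamma)$ be the sum, over all $v\in M$ and all unordered pairs of distinct branches through $v$, of the product of the two weights.

\begin{theorem}\label{thm:index}
For every smooth metric $g$ and every $p$, the width $\omega_p(g)$ is achieved by a configuration with
\begin{equation}\label{eq:new}
I(\Gamma):=\sum_jm_j\ind(\gamma_j)+\sum_j\binom{m_j}2\big(\ind(\gamma_j)-1\big)_++X(\Gamma)\le p,
\end{equation}
and in which every hyperbolic geodesic has multiplicity one.
\end{theorem}

On the long spheres of \cite{MSS1}, \eqref{eq:new} is an equality, while \eqref{eq:old} reads $1\le p$. A self-intersecting component of multiplicity $m$ gives $I\ge I_0+m^2-1$. So for the metrics of Theorem \ref{thm:elliptic} and $p\in\mathcal P$, the bound \eqref{eq:old} improves to $I_0\le(1-c^2)p+1$. For generic metrics we obtain the following answer to Question (2).

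\begin{theorem}\label{thm:generic}
Let $a_p>0$ be any sequence with $a_p=o(\sqrt p)$. For a $C^\infty$-generic metric on $M$, each $\omega_p$ is achieved by a unique configuration $\Gamma_p$, and the following hold.
\begin{itemize}
\item[(a)] If there is no elliptic geodesic, then every $\Gamma_p$ has multiplicity one.
\item[(b)] If there is an elliptic geodesic, then for infinitely many $p$ some component of $\Gamma_p$ has multiplicity greater than $a_p$, and $I_0(\Gamma_p)\le p-a_p^2$.
\end{itemize}
\end{theorem}

Thus, in the presence of an elliptic geodesic, multiplicity one and equality in \eqref{eq:old} both fail generically. A theorem of Contreras--Mazzucchelli shows how common this case is.

\begin{corollary}\label{cor:anosov}
For each $m\in\N$ there is a $C^2$-open and $C^2$-dense set of smooth metrics on $M$, each of which satisfies one of the following:
\begin{itemize}
\item the geodesic flow is Anosov, and every width is achieved with multiplicity one;
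\item some width is achieved only by configurations with a multiplicity greater than $m$.
\end{itemize}
If $\chi(M)\ge0$, only the second case occurs.
\end{corollary}

We do not claim that \eqref{eq:new} is an equality in general. Nor do we decide whether generic multiplicities reach a fixed positive multiple of $\sqrt p$ infinitely often.

\subsection{Main ideas}
All our arguments deform the metric and follow the width.

For Theorem \ref{thm:elliptic}, we build a path of metrics along which the area increases, while the first variation of length is nonpositive for every geodesic except one. By the Weyl law, the exceptional geodesic carries a definite fraction of $\omega_p$. The conformal factor varies essentially by $-\Delta\Psi$, where $\Psi$ is a bump function across an elliptic geodesic $\gamma$. This shortens every orbit that meets its support, apart from those in a thin solid torus around $\gamma$. We arrange that the return map of that torus is conjugate to a rotation, so that it usually contains just one closed orbit.

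Applying a Weyl law along a path is an idea of Irie \cite{Irie}, and differentiating the widths is due to Marques--Neves--Song \cite{MNS}. See \cite{Cl1,Cl2} for recent closing lemmas for geodesic flows. Degenerate elliptic points of area-preserving maps are produced near a given elliptic point in \cite{GT}. Our linearization combines a Radon transform with the Nash--Moser theorem, as in the constructions of Zoll metrics and Zoll families in \cite{Gui,AMN}.

For a hyperbolic geodesic, we shorten a thin strip along it without creating new geodesics of bounded length. A mod $2$ cycle can profit from this only once. For \eqref{eq:new}, we make a repeated elliptic component hyperbolic by a $C^1$-small perturbation. It then splits into fewer and longer components, and induction reduces the problem to \eqref{eq:old}. Both statements are suggested by the generators and the index of embedded contact homology \cite{Hut}, which we do not use.

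\subsection{Paper organization}
\begin{itemize}
\item \S\ref{sec:back} states the results that we quote.
\item \S\ref{sec:prelim} fixes notation and treats compactness and genericity.
\item \S\ref{sec:hyp} and \S\ref{sec:index} prove Theorem \ref{thm:index}.
\item \S\ref{sec:mult} proves Theorem \ref{thm:elliptic}, independently of \S\S\ref{sec:hyp}--\ref{sec:index}, and deduces the remaining results.
\item \S\ref{sec:app} constructs a right inverse needed in \S\ref{sec:mult}.
\end{itemize}

\section{Background}\label{sec:back}

\subsection{The volume spectrum}
Let $\mathcal Z_1$ be the space of boundaries $\partial\Omega$ of sets of finite perimeter in $M$, with the flat topology. The map $\Omega\mapsto\partial\Omega$ is a double cover whose deck transformation is complementation. Let $\bar\lambda\in H^1(\mathcal Z_1;\Z_2)$ be its class. A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite cubical complex to $\mathcal Z_1$ with $\Phi^*\bar\lambda^p\ne0$ and with no concentration of mass. The last condition means that the mass of $\Phi(x)$ in balls of radius $r$ tends to zero uniformly as $r\to0$. Then
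\[
\omega_p(g)=\inf_\Phi\sup_x\mathbf M_g(\Phi(x));
\]
see \cite[\S2]{CM}. If $g'\le c^2g$, then $\omega_p(g')\le c\,\omega_p(g)$. Hence $\omega_p$ is $C^0$-continuous, and $\log\omega_p$ is Lipschitz along smooth paths of metrics, uniformly in $p$.

\begin{theorem}\label{thm:known}
The following statements concern smooth metrics on $M$.
\begin{itemize}
\item[(a)] \cite{CM} Every $\omega_p(g)$ is achieved by a configuration.
\item[(b)] \cite{LMN} $\omega_p(g)/\sqrt p$ converges to $\sqrt{\Area(g)}$ times a universal positive constant.
\item[(c)] \cite{MSS1} For generic $g$, no finite union of geodesics has three branches through a point.
\item[(d)] \cite{MSS2} For $g$ as in \textup{(c)}, every $\omega_p(g)$ is achieved by a configuration for which the sum of the indices of the components, plus the number of intersection points, is at most $p$.
\item[(e)] \cite[Theorem A]{CoM} There is a $C^2$-open dense set of metrics, each of which is Anosov or has a geodesic whose Floquet multipliers have modulus one.
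\end{itemize}
\end{theorem}

Part (d) is used only for \eqref{eq:new} and the resulting bounds on $I_0$.

\subsection{Birkhoff normal form}
Let $P$ be an area-preserving germ at an elliptic fixed point with rotation number $\theta$, where $j\theta\notin\Z$ for $1\le j\le2N+2$. In a suitable area-preserving complex coordinate,
\[
P(z)=z\exp\big(2\pi i(\tau_0+\tau_1|z|^2+\dots+\tau_N|z|^{2N})\big)+O(|z|^{2N+2}),\qquad\tau_0=\theta.
\]
The coordinate and the \emph{Birkhoff invariants} $\tau_j$ depend smoothly on parameters. Suppose we compose $P$ with the flow of a Hamiltonian whose leading term is homogeneous of degree $2j+2$. Then $\tau_0,\dots,\tau_{j-1}$ do not change, and the derivative of $\tau_j$ is a nonzero multiple of the mean of that term over $|z|=1$.

\subsection{The Nash--Moser theorem}
We use the terminology of \cite{Ham}. Composition, inversion of diffeomorphisms, integration, and solution of ordinary differential equations are smooth tame operations \cite[Part II]{Ham}.

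\begin{theorem}[{\cite[III.1.1.3]{Ham}}]\label{thm:NM}
Suppose that the derivative of a smooth tame map, from an open subset of a tame Fr\'echet space to a tame Fr\'echet space, has a smooth tame family of right inverses. Then the map has a smooth right inverse near each of its values.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
Let $\gamma$ be a geodesic of length $\ell$. A point of $\gamma$ is \emph{simple} if it is not a self-intersection. We call $\gamma$ \emph{nondegenerate} if it has no nonzero periodic normal Jacobi field. The normal exponential map $\pi$ immerses a neighborhood of the zero section, which we call the \emph{tube}. In Fermi coordinates on the tube, $(s+\ell,r)\sim(s,\pm r)$ and
\[
g=dr^2+J^2ds^2,\qquad J_{rr}=-KJ,\qquad J(s,0)=1,\quad J_r(s,0)=0.
\]
We write $K(s)$ for the curvature along $\gamma$. The orbits of a conformal metric $Eg$ that are graphs $r=r(s)$ solve Hamilton's equations, with time $s$ and momentum $q$, for
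\begin{equation}\label{eq:ham}
H=-J\sqrt{E-q^2}.
\end{equation}
For $E=1$ these are
\begin{equation}\label{eq:graph}
r'=Jq/\sqrt{1-q^2},\qquad q'=J_r\sqrt{1-q^2}.
\end{equation}
The Poincar\'e map is the return map to $s=0$, including the sign above. It preserves $dr\wedge dq$.

\subsection{Compactness}
We write $\Gamma_k\to\Gamma$ if the number of components and their multiplicities do not depend on $k$, each component converges in $C^2$ to an iterate of a geodesic, and the limits add up to $\Gamma$. A component converging to the $n$-th iterate has \emph{degree} $n$.

\begin{lemma}\label{lem:compact}
Let $g_k\to g$ in $C^1$, and let $\Gamma_k$ achieve $\omega_p(g_k)$. Then a subsequence converges to a configuration achieving $\omega_p(g)$. Suppose also that $g_k\to g$ in $C^2$ and that all iterates of $\gamma$ are nondegenerate. Then a component converging to an iterate of $\gamma$ is, for large $k$, the continuation of $\gamma$.
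\end{lemma}
\begin{proof}
The Christoffel symbols converge uniformly. So the components have bounded $g$-curvature, and their lengths are bounded above and below. Arzel\`a--Ascoli, the geodesic equation and continuity of $\omega_p$ give the first claim. In the second, the Poincar\'e maps converge in $C^1$, so any given iterate has a unique fixed point near $0$.
\end{proof}

\subsection{Generic metrics and generic paths}
Let $\cR$ be the set of bumpy metrics that satisfy Theorem \ref{thm:known}(c) and whose geodesics have rationally independent lengths. This set is $C^\infty$-residual. Indeed, below a fixed length, nondegeneracy of all geodesics and iterates is open and dense \cite{Ano}, and leaves finitely many geodesics. Their lengths can be varied independently, by conformal factors supported near simple points and having zero normal derivative along the geodesic. So each given rational relation fails on an open dense set.

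For $g\in\cR$ exactly one configuration achieves $\omega_p(g)$. We call it $\Gamma_p(g)$.

The next lemma is a variant of \cite[Lemma 2]{MNS}.

\begin{lemma}\label{lem:path}
Let $g_t$, $t\in[0,T]$, be a smooth path and let $B\subset M$ be compact. Suppose that for almost every $t$ all $g_t$-geodesics contained in $B$ are nondegenerate. Then there are arbitrarily $C^\infty$-small functions $h$, vanishing on $B$, with the following property. For almost every $t$, every $p$, and every $\Gamma$ achieving $\omega_p(e^hg_t)$,
\[
\frac d{dt}\omega_p(e^hg_t)=\frac{\partial}{\partial t'}\Big|_{t'=t}\length_{e^hg_{t'}}(\Gamma).
\]
\end{lemma}
\begin{proof}
Let $\{f_i\}$ be $C^1$-dense in $C_c^\infty(M\setminus B)$. Take $h=\sum x_if_i$, with the $x_i$ independent and uniformly distributed in rapidly shrinking intervals about $0$.

Fix $t$. If an $e^hg_t$-geodesic leaves $B$, it has simple points outside $B$. So for each nonzero periodic normal Jacobi field $u$ along it, some $f_i$ satisfies $\int\langle\nabla f_i,u\rangle\ne0$. Hence for some $n$ the closed geodesic equation, with $x_1,\dots,x_n$ as additional unknowns, is transverse at this geodesic. For fixed $n$ and $x_{n+1},x_{n+2},\dots$, the transverse solutions form a second countable $n$-manifold. The degenerate ones are critical points of its projection to $\R^n$. By the theorems of Sard and Fubini, almost surely every geodesic leaving $B$ is nondegenerate.

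Since $h$ vanishes to infinite order on $B$, Fubini's theorem now gives an $h$ such that all geodesics of $e^hg_t$ are nondegenerate for almost every $t$. Configurations of nondegenerate geodesics lie on countably many smooth branches. Let $L(t)$ be the length along one branch. A point of $\{t:L(t)=\omega_p(e^hg_t)\}$ at which the two derivatives exist and differ is isolated in this set. There are only countably many such points, and $L'(t)$ is the right side of the claimed formula.
\end{proof}

\section{Hyperbolic components}\label{sec:hyp}

Let $\gamma(0)$ be a simple point of a geodesic, and let $\delta>0$ be small.

\begin{lemma}\label{lem:slit}
Fix $0<\kappa<1$ and $\delta_1<\delta$. Let $g_w\ge(1-\kappa)^2g$ be metrics that equal $g$ outside $\{|s|\le\delta_1,\ |r|\le w\}$. Then
$\liminf_{w\to0}\omega_p(g_w)\ge\omega_p(g)-2\kappa\delta$.
\end{lemma}
\begin{proof}
Let $\Sigma=\{|s|\le\delta,\ r=0\}$ and $D=\{|r|\le\eps(\delta-|s|)\}$. With a fixed cutoff $\zeta$ equal to $1$ near $0$, the formula
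\[
\iota(s,r)=\big(s,\ r+\mathrm{sign}(r)\,\eps(\delta-|s|)_+\zeta(r)\big)
\]
defines a locally $(1+C\eps)$-bi-Lipschitz homeomorphism $M\setminus\Sigma\to M\setminus D$. For a set $\Omega$ of finite perimeter put $\Omega'=\iota^{-1}(\Omega)$.

For almost every $s$ at which the two traces of $\Omega'$ on $\Sigma$ differ, the vertical segment of $D$ over $s$ meets the reduced boundary of $\Omega$. So the mass of $\partial\Omega'$ on $\Sigma$ is at most
\[
\min\{2\delta,(1+C\eps)\|\partial\Omega\|_g(D)\}\le2\kappa\delta+(1-\kappa)(1+C\eps)\|\partial\Omega\|_g(D).
\]
For small $w$ we have $g_w=g$ outside $D$, and therefore
\[
\mathbf M_g(\partial\Omega')\le(1+C\eps)\mathbf M_{g_w}(\partial\Omega)+2\kappa\delta.
\]
The map $\Omega\mapsto\Omega'$ is continuous and commutes with complementation, so the induced map of $\mathcal Z_1$ preserves $\bar\lambda$. The mass of $\partial\Omega'$ in a ball of radius $R$ is at most $CR$ plus a constant times the mass of $\partial\Omega$ in two balls of radius $CR$. Hence $p$-sweepouts go to $p$-sweepouts. Let $w\to0$ and then $\eps\to0$.
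\end{proof}

\begin{proposition}\label{prop:hyp}
For $g\in\cR$, every hyperbolic component of $\Gamma_p(g)$ has multiplicity one.
\end{proposition}
\begin{proof}
Let $\gamma$ be such a component, with multiplicity $m$. Put $L=\omega_p(g)+1$.

\emph{Choice of a point.} Let $u_\pm$ be Jacobi fields with Floquet multipliers $\lambda^{\pm1}$, $|\lambda|>1$, and let $W=u_+'u_--u_+u_-'$. The linear Poincar\'e map based at $s$ has upper right entry $(\lambda-\lambda^{-1})u_+(s)u_-(s)/W$. The function $u_+u_-/W$ is positive on a nonempty open set. Indeed, it changes sign at any zero, and if it has no zero then its reciprocal $(\log|u_+/u_-|)'$ has positive mean.

Place $s=0$ in this open set, at a simple point lying on no other geodesic of length at most $L$. After changing its sign if necessary, the linear Poincar\'e map $\left(\begin{smallmatrix}A&B\\ *&*\end{smallmatrix}\right)$ has $\lambda>1$ and $B>0$. The sign does not affect the quantities $|r|$ and $q/r$ used below.

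\emph{An invariant cone.} Consider systems on $s\in\R$ of the form
\begin{equation}\label{eq:lin}
r'=\alpha q,\qquad q'=(-K+e+Q)r,
\end{equation}
where $Q\ge0$ vanishes unless $|s|\le\delta$ modulo $\ell$. We claim that if $\delta$, $\sup|\alpha-1|$ and $\sup|e|$ are small, then some solution grows exponentially, however large $Q$ is.

Let $z=q/r$ and let $z_+$ be the slope of the expanding eigenvector. Fix $\eta>0$ with $\lambda-B\eta>1$. On the cone $z\ge z_+-\eta$, the linear Poincar\'e map multiplies $|r|$ by $A+Bz\ge\lambda-B\eta$. It sends $z$ to
\[
z_++\frac{z-z_+}{\lambda(A+Bz)}\ge z_+-\frac\eta\lambda .
\]
Both expressions increase with $z$. So the same holds, with slightly worse constants, for the transition map of \eqref{eq:lin} from $\delta$ to $\ell-\delta$ and its translates by multiples of $\ell$. On the remaining intervals $z'\ge-C(1+z^2)$ and $(\log|r|)'=\alpha z$. There the lower bounds for $z$ and $\log|r|$ decrease by only $O(\delta)$. This proves the claim. Fix such a $\delta$, so small that $\Sigma=\gamma([-\delta,\delta])$ consists of simple points and misses the other geodesics of length at most $L$.

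\emph{The deformation.} Let $a\in C_c^\infty((-\delta,\delta);[0,1])$ equal $1$ on an interval of length $\delta'>\delta$. Let $b\ge0$ be an even bump function supported in $[-1,1]$, nonincreasing on $[0,1]$, with $b(0)=1$. Put
\[
g_{t,w}=dr^2+\tilde J^2ds^2,\qquad\tilde J=J\big(1+ta(s)b(r/w)\big)^{-1/2}.
\]
We claim that for all small $t,w>0$, every $g_{t,w}$-geodesic of length at most $L$ is $\gamma$ or misses the support of the deformation. Let $\sigma_k$ be counterexamples with $t_k,w_k\to0$, parametrized by arclength.

Near $\Sigma$, the momentum $j=\tilde J^2\dot s$ has bounded derivative $\tilde J\tilde J_s\dot s^2$, and $\dot r^2=1-j^2/\tilde J^2$. So along a subsequence the positions, $\dot s$ and $\dot r^2$ converge uniformly. Since each $\dot r$ is continuous, it can change sign only where it vanishes, and so $\dot r$ also subconverges uniformly. Thus $\sigma_k$ subconverges in $C^1$ to a closed unit speed curve, which solves the $g$-geodesic equation off $\Sigma$. It crosses $\Sigma$ smoothly at transverse intersections, and it cannot leave $\gamma$ tangentially. Hence it is an iterate of a $g$-geodesic of length at most $L$. As it meets $\Sigma$, it is an iterate of $\gamma$.

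So $\sigma_k$ is a graph over this iterate. Since $-xb'(x)\ge0$, equation \eqref{eq:graph} for $\tilde J$ shows that its coordinates $(r,q)$ solve a periodic system \eqref{eq:lin} with $\alpha\to1$ and $e\to0$. The monodromy of this system has determinant one, and some solution grows exponentially. So zero is its only bounded solution. Thus $\sigma_k=\gamma$, a contradiction.

\emph{Conclusion.} A configuration achieving $\omega_p(g_{t,w})$ is therefore a $g$-configuration, of $g$-length $\omega_p(g)+O(t)$. There are finitely many of bounded length, so it equals $\Gamma_p(g)$ for small $t$, uniformly in $w$. With $\kappa=1-(1+t)^{-1/2}$ we obtain
$\omega_p(g_{t,w})\le\omega_p(g)-m\kappa\delta'$.
Lemma \ref{lem:slit} gives $m\delta'\le2\delta$, so $m=1$.
\end{proof}

\section{Weighted index upper bound}\label{sec:index}

\subsection{Lower semicontinuity}
\begin{lemma}\label{lem:lsc}
Let $g_k\to g$ in $C^1$ with uniformly bounded curvature, and let $\Gamma_k\to\Gamma$. Suppose that for each component $\gamma$ of $\Gamma$ there is a continuous periodic function $\underline K(s)$ such that
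\begin{itemize}
\item $-d^2/ds^2-\underline K$ has $\ind(\gamma)$ negative eigenvalues on the normal bundle of $\gamma$;
\item $K_{g_k}\ge\underline K(s)-o(1)$ along the components of $\Gamma_k$ converging to iterates of $\gamma$.
\end{itemize}
Then $I(\Gamma)\le I(\Gamma_k)$ for large $k$. In particular, this holds if $g_k\to g$ smoothly.
\end{lemma}
\begin{proof}
A crossing of two branches of $\Gamma$ with weights $m,m'$ gives crossings of $\Gamma_k$ of total weight $mm'$, at angles bounded below. These account for $X(\Gamma)$. We account for the other terms using indices and crossings at small angles.

Fix a component $\gamma$ with multiplicity $m$ and index $i\ge1$. Let $\sigma_a$ be the components converging to its iterates, with degrees $n_a$ and multiplicities $m_a$. Thus $\sum m_an_a=m$.

We use the oscillation theorem for periodic and antiperiodic problems \cite[Ch.~8, Theorem 3.1]{CL}. The $j$-th eigenfunction has $j-1$ or $j$ zeros, and this number is even exactly when the bundle is trivial. Let $\phi$ be the $i$-th eigenfunction of $-d^2/ds^2-\underline K$, with $z\in\{i-1,i\}$ zeros.

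\emph{Indices.} Lift to the $n$-fold cover. If $z=i$, the lift of $\phi$ has $ni$ zeros, so there are at least $ni$ negative eigenvalues. If $z=i-1>0$, the $(i-1)$-st eigenfunction also has $z$ zeros, and the two lifts show that there are at least $nz+1$. If $z=0$, there is at least one. Transplanting test functions, in all cases
\begin{equation}\label{eq:satindex}
\ind(\sigma_a)\ge n_a(i-1)+1.
\end{equation}

\emph{Crossings.} Cut the tube along a fiber over which there is no crossing, chosen very near a zero of $\phi$ if $z>0$. This divides $\sigma_a$ into $n_a$ strands. Apply \eqref{eq:graph} in $g_k$-Fermi coordinates along one strand. The height $v$ of any other strand satisfies
\[
v'=(1+o(1))q,\qquad q'=-bv,\qquad b\ge\underline K-o(1).
\]
Each nodal interval of $\phi$, slightly shrunk, has negative first Dirichlet eigenvalue. By Sturm comparison $v$ vanishes in it. So any two strands cross at least $z$ times.

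The number of their crossings has the parity of $z$ exactly when their initial points and their final points are in the same order on the cutting fiber. The return permutation of $\sigma_a$ is an $n_a$-cycle, so it has at least $n_a-1$ inversions. Hence $\sigma_a$ has at least $(i-1)\binom{n_a}2+n_a-1$ self-crossings in the tube. It crosses $\sigma_b$ there at least $(i-1)n_an_b$ times.

Together with \eqref{eq:satindex}, these crossings contribute to $I(\Gamma_k)$ at least
\begin{multline*}
\sum_a\big[m_a(n_a(i-1)+1)+m_a^2(n_a-1)\big]\\
+(i-1)\Big[\sum_a\Big(\binom{m_a}2n_a+m_a^2\binom{n_a}2\Big)+\sum_{a<b}m_an_am_bn_b\Big].
\end{multline*}
The first sum is at least $mi$, and the last bracket equals $\binom m2$.
\end{proof}

\subsection{Index bound}
\begin{proof}[Proof of Theorem \ref{thm:index}]
It suffices to prove $I(\Gamma_p(g))\le p$ for $g\in\cR$. The theorem then follows by smooth approximation, using Lemmas \ref{lem:compact} and \ref{lem:lsc} and Proposition \ref{prop:hyp}. Note that all iterates of a hyperbolic geodesic are nondegenerate, and that its continuation is hyperbolic.

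We induct on $\nu(\Gamma)=\sum m_j$, where $\Gamma=\Gamma_p(g)$, for all $g\in\cR$ at once. If every $m_j$ equals $1$, the claim is Theorem \ref{thm:known}(d). Otherwise let $\gamma$ have multiplicity at least $2$. By Proposition \ref{prop:hyp} it is elliptic. Put $s=0$ at a point lying on only one branch of $\Gamma$. The linear Poincar\'e map has trace $T\in(-2,2)$, so its upper right entry $B$ is nonzero.

Let $a\ge0$ be smooth, supported in $(0,\delta)$, with integral one. For bounded $f$, the monodromy of $u''+(K+af)u=0$ has trace
\[
T-B\int af\,ds+O(\delta),
\]
where the error depends on $f$ only through $\sup|f|$. Put $\kappa=(T+3)/B$. Let $\Lambda$ be a slight closed enlargement of the interval between $0$ and $\kappa$. Fix $\delta$ so small that the trace is uniformly below $2$ for all $f$ with values in $\Lambda$, and below $-2$ for $f\equiv\kappa$.

Choose an even $F\in C_c^\infty(\R)$ with $F''(0)=\kappa$ and $F''(\R)\subset\Lambda$. This is possible because $0$ is interior to $\Lambda$. Define
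\[
g_\eta=dr^2+\big(J-\eta^2a(s)F(r/\eta)\big)^2ds^2.
\]
As $\eta\to0$, $g_\eta\to g$ in $C^1$, and its curvature is $K+aF''(r/\eta)+o(1)$. We record three properties.
\begin{enumerate}
\item For small $\eta$, the curve $\gamma$ is a hyperbolic geodesic of $g_\eta$.
\item No other $g_\eta$-geodesics converge to $\gamma$ with degree one. Such a graph would solve $r'=(1+o(1))q$, $q'=-(K+af+o(1))r$, where $f=F'(r/\eta)/(r/\eta)$ takes values in $\Lambda$. This system has trace below $2$, so it has no nonzero periodic solution.
\item Lemma \ref{lem:lsc} applies, with $\underline K=K+a\min\Lambda$ along $\gamma$. Indeed, the trace stays below $2$ on the segment from $K$ to $\underline K$, so no eigenvalue crosses zero.
\end{enumerate}

For each $\eta$ take $g_{\eta,k}\in\cR$ tending smoothly to $g_\eta$, with $\Gamma_p(g_{\eta,k})\to\Gamma_\eta$. By (1), Proposition \ref{prop:hyp} and Lemma \ref{lem:compact}, $\gamma$ has multiplicity at most one in $\Gamma_\eta$. Along a sequence $\eta\to0$ we have $\Gamma_\eta\to\Gamma$. By (2), some component of $\Gamma_\eta$ has degree at least two. Therefore
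\[
\nu(\Gamma_p(g_{\eta,k}))\le\nu(\Gamma_\eta)<\nu(\Gamma).
\]
The induction hypothesis and two applications of Lemma \ref{lem:lsc} give $I(\Gamma)\le I(\Gamma_\eta)\le p$.
\end{proof}

\section{Higher multiplicity}\label{sec:mult}

\subsection{Elliptic geodesics without twist}
We need the following form of the perturbation lemma of Klingenberg--Takens \cite{KT}.

\begin{lemma}\label{lem:KT}
Fix $d\ge1$ and an arc of simple points of a geodesic $\gamma$. There is a finite-dimensional family of conformal deformations, supported near that arc and keeping $\gamma$ a geodesic, on which the $d$-jet of the Poincar\'e map is a submersion at the origin into the group of area-preserving $d$-jets fixing $0$.
\end{lemma}
\begin{proof}
The Lie algebra of the group consists of polynomial Hamiltonians with terms of degrees $2,\dots,d+1$. Vary $E$ by $b(s)r^j$, cut off in $r$. By \eqref{eq:ham}, the Hamiltonian of the resulting variation is
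\[
-\tfrac12\int b(s)L_s(z)^j\,ds+O(|z|^{j+1}),
\]
where $L_s(z)$ is the value at $s$ of the Jacobi field with initial data $z$. On a short arc the linear forms $L_s$ are pairwise nonproportional, so their $j$-th powers span the homogeneous polynomials of degree $j$. The derivative is thus triangular and surjective.
\end{proof}

\begin{proposition}\label{prop:flat}
Suppose $g_0$ has an elliptic geodesic, and let $N\ge1$. There are metrics arbitrarily $C^\infty$-close to $g_0$ with an elliptic geodesic $\gamma$ such that
\begin{itemize}
\item[(i)] $\theta$ is irrational and $\tau_1=\dots=\tau_N=0$;
\item[(ii)] $\gamma$ has self-intersections, all of them double points, and $\gamma(0)$ is simple;
\item[(iii)] every normal Jacobi field vanishes at some $s\in(0,\ell)$ for which $\gamma(s)$ is simple.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{A family of closed geodesics.} Let $\gamma_0$ be the given geodesic, with $\gamma_0(0)$ simple. By Lemma \ref{lem:KT} we may assume that its rotation number $\theta$ is irrational and that $\tau_1\ne0$. By the normal form and Borel's lemma, in some smooth coordinate its Poincar\'e map $P$ agrees to infinite order at $0$ with
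\[
R(z)=ze^{2\pi i\Theta(|z|^2)},\qquad\Theta(0)=\theta,\quad\Theta'(0)\ne0.
\]
For each large prime $n$, choose a fraction with denominator $n$ at distance between $1/n$ and $2/n$ from $\theta$, on the side given by $\Theta'(0)$. It determines a circle $C_n$, of radius $\rho_n\asymp n^{-1/2}$, whose points have period exactly $n$ under $R$.

Write $O(n^{-\infty})$ for quantities that decay faster than any power of $n$ in every $C^l$ norm. For $|i|\le n$, the maps $R^i$ preserve $|z|$ and have derivatives bounded polynomially in $n$. So $F_i=R^{-i}PR^{i-1}$ equals $\mathrm{id}+O(n^{-\infty})$ on $|z|\le3\rho_n$. Since $R^{-j}P^j=F_j\circ\dots\circ F_1$,
\begin{equation}\label{eq:close}
P^j=R^j+O(n^{-\infty})\quad\text{on }|z|\le2\rho_n,\text{ uniformly for }1\le j\le n.
\end{equation}

After rotating $z$, the function $r/\rho_n$ on $C_n$ converges smoothly to a nonzero multiple of $\cos\varphi$, where $\varphi=\arg z$. Each $\varphi$ near $\pi/2$ has one partner $\hat\varphi$ near $-\pi/2$ with the same value of $r$, and $\varphi-\hat\varphi$ has derivative near $2$. Choose $\varphi$ near $\pi/2$ with $\varphi-\hat\varphi\in\pi/n+(2\pi/n)\Z$, and call this point $z_*$. Then
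\begin{equation}\label{eq:sep}
|r(R^jz_*)-r(z_*)|\ge cn^{-3/2},\qquad0<j<n.
\end{equation}

For $|x|\le n^{-2}$, let $z_x\in C_n$ be the point near $z_*$ with $r(z_x)=r(z_*)+x$. By \eqref{eq:close}, its orbit closes after $n$ turns up to an error $O(n^{-\infty})$. Interpolate between the two ends over $|s|\le n^{-2}/4$. We obtain smooth closed curves $\sigma_x$ whose curvature vectors are $O(n^{-\infty})$ and vanish outside the interpolated arcs. Near these arcs the curves foliate a box with coordinates $|s|,|x|\le n^{-2}$. By \eqref{eq:close} and \eqref{eq:sep}, no other arc of any $\sigma_x$ meets the box.

Define $f$ in the box by requiring that $f=0$ on $\sigma_0$ and that the normal part of $\nabla f$ be the curvature vector of $\sigma_x$. This is solved by integration along the orthogonal trajectories of the foliation. Along them $s$ changes by $o(n^{-2})$, so $f=0$ for $|s|\ge n^{-2}/2$. Cut $f$ off in the region $|x|\ge n^{-2}/2$. Then $f=O(n^{-\infty})$. After multiplying the metric by $e^{2f}$, all $\sigma_x$ with $|x|<n^{-2}/2$ are geodesics.

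Put $\gamma=\sigma_0$. It is primitive, since it crosses the box once. It intersects itself, since otherwise the $n$-cycle permuting its strands would preserve or reverse their order. The Jacobi fields of the elliptic geodesic $\gamma_0$ oscillate, so for large $n$ every Jacobi field of $\gamma$ has at least two zeros in $(0,\ell)$. These properties survive the small perturbations below.

\emph{Removing the twist.} The Poincar\'e map $P$ of $\gamma$ fixes an arc pointwise. Choose area-preserving coordinates $(x,y)$ in which this arc is $y=0$, and let $d=2N+1$. On polynomials modulo terms of degree greater than $d$, the operator $P^*$ is unipotent, and $P^*-1$ takes values in the ideal $(y)$. Hence $\log P^*$ is the jet of a vector field vanishing on $y=0$. Its flow has coefficients polynomial in time and preserves area at integer times, so it preserves area at all times. Thus the $d$-jet of $P$ is that of the time-one map of a Hamiltonian $y^2h(x,y)$.

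Change $h$ slightly so that $h(0)\ne0$. Complete $Y=y\sqrt{|h|}$ to area-preserving coordinates $(X,Y)$ centered at $0$. The Hamiltonian is now $\pm Y^2$, and the time-one map of $\pm(Y^2+\eps^2X^2)$ is conjugate to a rotation by $\pm2\eps$. So the jet of $P$ is a limit of jets satisfying (i). By Lemma \ref{lem:KT}, an arbitrarily small perturbation achieves (i).

\emph{General position.} Choose $\gamma(0)$ simple. By Theorem \ref{thm:known}(c), after a further small perturbation the continuation of $\gamma$ has only double points. By Sturm comparison, small changes of $K$ along simple arcs ensure that no two of the parameters in $(0,\ell)$ of these double points are conjugate. The submersion of Lemma \ref{lem:KT} is stable under small changes of the metric. So we can restore the $d$-jet, and with it (i), by a small deformation supported between $s=0$ and the first double point. This changes neither the curve nor conjugacy between its double points. Every Jacobi field has two zeros in $(0,\ell)$, and they cannot both be double points. This is (iii).
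\end{proof}

\subsection{Construction of a path of metrics}
Fix an integer $N\ge3$, and let $g$ and $\gamma$ be as in Proposition \ref{prop:flat}. Gradients, Laplacians and arclength refer to $g$. Constants may depend on $g$, $\gamma$ and $N$.

Let $\beta>0$ be the modulus of a complex Floquet solution $u$ of the Jacobi equation, normalized by $\mathrm{Im}(\bar uu')=1$. Then $\beta$ is $\ell$-periodic and
\[
\beta''+K\beta=\beta^{-3}.
\]
The Jacobi fields are $A\beta\sin(\vartheta+\vartheta_0)$, where $\vartheta(s)=\int_0^s\beta^{-2}$. Put $y=r/\beta(s)$. Even functions of $y$ are well defined on the tube, also when $\gamma$ is one-sided.

We fix a smooth even cutoff $\chi$, supported in $(-1,1)$, equal to $1$ on $[-0.95,0.95]$ and nonincreasing on $[0,1]$, such that $\psi(x)=\chi(x)(1-x^2)^2$ satisfies
\begin{equation}\label{eq:abel}
\int_{-\pi/2}^{\pi/2}\psi''(A\sin\vartheta)\,d\vartheta>0\qquad\text{for }0.85\le A\le2.
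\end{equation}
To see that it exists, first replace $\psi$ by $\psi_0=(1-x^2)_+^2$. For $A\le1$ the integral is $\pi(6A^2-4)>0$. For $A>1$, two integrations by parts turn it into $\int_{-1}^1\psi_0\,\partial_x^2(A^2-x^2)^{-1/2}dx>0$. It is continuous in $A$. Now cut off at distance of order $\eta$ from $\pm1$. Then $\psi''$ is bounded independently of $\eta$, and the integrand changes only on a set of measure $O(\sqrt\eta)$. This gives \eqref{eq:abel}.

For small $\rho>0$, $t$ and $c=(c_3,\dots,c_{N+2})$, define
\begin{equation}\label{eq:E}
\Phi=t(\rho^2-y^2)^2+\sum_{j=3}^{N+2}c_jy^{2j},\qquad\Psi=\chi(y/\rho)\Phi,\qquad E=1+\pi_*\big(\rho\Psi-\Delta\Psi\big).
\end{equation}
Here $\pi_*$ sums over preimages in the tube. The pullback of $E-1$ to the tube consists of $\rho\Psi-\Delta\Psi$ and, near each double point, a term from the other branch. Replace $\Psi$ by $\Phi$ in the first of these, and let $P_{\rho,t,c}$ be the resulting return map. It is defined on a fixed neighborhood of $0$, and it is the return map of $Eg$ for orbits staying in $|y|\le0.95\rho$.

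\begin{lemma}\label{lem:family}
The family $P_{\rho,t,c}$ extends smoothly across $\rho=0$. There is a smooth function $c(\rho,t)$ near $0$, with $c(\rho,0)=0$, such that the fixed point of $P_{\rho,t,c(\rho,t)}$ has $\tau_1=\dots=\tau_N=0$. Its rotation number satisfies $\partial_t\theta\ne0$.
\end{lemma}
\begin{proof}
Smoothness is clear away from the double points. Near one of them, let $\tilde y$ be the function $y$ of the other branch. It is transverse to $\gamma$, so we may use it as time. Hamilton's equations then differentiate the metric only at fixed $\tilde y$. Their right side is a smooth function of the state, the parameters, $\tilde y$ and $x=\tilde y/\rho$, and the other branch contributes only for $|x|<1$.

Split the passage at $\tilde y=\pm\rho$, and use $x\in[-1,1]$ as time on the middle part. Each of the three transition maps is area-preserving and smooth in all parameters through $\rho=0$, where the middle one is the identity. So $P_{0,t,c}$ is the return map of $(1-\Delta\Phi)g$ with $\Phi=\sum_{j\ge2}c_jy^{2j}$ and $c_2=t$.

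We have $\Delta y^{2j}=2j(2j-1)\beta^{-2}y^{2j-2}+O(y^{2j-1})$. As in Lemma \ref{lem:KT}, the variation in $c_j$ at the origin has a Hamiltonian whose leading term has degree $2j-2$ and a definite sign. Hence the matrix $\partial(\tau_0,\dots,\tau_N)/\partial(c_2,\dots,c_{N+2})$ is triangular and invertible. Also $P_{\rho,0,0}$ is the Poincar\'e map of $g$. The implicit function theorem finishes the proof.
\end{proof}

From now on $c=c(\rho,t)$, $\mu=(\rho,t)$ and $P_\mu=P_{\rho,t,c}$. The fixed point $z_\mu$ is $0$ when $\rho t=0$. The normal form gives a smooth family $Q_\mu$ of area-preserving maps, smoothly conjugate to the rotations by $2\pi\theta(\mu)$, with
\begin{equation}\label{eq:PQ}
P_\mu(z)-Q_\mu(z)=O(|z-z_\mu|^{2N+2}).
\end{equation}

\subsection{Exact linearization}
We now remove the error in \eqref{eq:PQ}. By (iii) and compactness, there is $a\in C_c^\infty((0,\ell))$, nonnegative and supported on simple points, such that $\vartheta(\{a>0\})$ covers $\R/\pi\Z$. Let $\mathcal F=C^\infty(\R/\ell\Z\times[-1,1])$. For $f\in\mathcal F$, add to $E$ the term
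\begin{equation}\label{eq:corr}
\rho^2\chi(y/\rho)\,a(s)\,f(s,y/\rho).
\end{equation}
On the section $s=0$ we use the scaled coordinates
\[
Z=\rho^{-1}(r/\beta,\ \beta q-\beta'r),
\]
and we write $D_R=\{|Z|\le R\}$.

\begin{proposition}\label{prop:exact}
There is a smooth map $\mu\mapsto f_\mu\in\mathcal F$, defined near $0$, such that for $f=\rho^{2N}f_\mu$ and $\rho>0$ the return map equals $Q_\mu$ on $D_{0.9}$.
\end{proposition}
\begin{proof}
We first check that the scaled return map $P_{\mu,f}$ on $D_{0.94}$ is a smooth tame function of $(\mu,f)$ near $(0,0)$, including $\rho=0$. Cover the support of $a$ by finitely many intervals without double points. There the variables $(r,q)/\rho$ have Hamiltonian
\[
\rho^{-2}\big(1-J\sqrt{E-q^2}\big).
\]
It is smooth through $\rho=0$, because $J-1$, $E-1$ and $q^2$ are divisible by $\rho^2$ in these variables. On the remaining intervals the unscaled transition maps are independent of $f$, smooth in $\mu$, and fix $0$ when $\rho=0$. So their rescalings are smooth as well, as is that of $Q_\mu$.

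At $(\mu,f)=(0,0)$ the orbit of $Z$ has scaled height
\begin{equation}\label{eq:Y0}
Y_0(s,Z)=Z_1\cos\vartheta(s)+Z_2\sin\vartheta(s).
\end{equation}
In particular, for $(\mu,f)$ near $(0,0)$ the orbits from $D_{0.94}$ stay where $\chi=1$.

The map $Q_\mu^{-1}P_{\mu,f}:Z\mapsto\hat Z$ is area-preserving and near the identity. Let $\cS(\mu,f)\in C^\infty(D_{0.9})/\R$ be its generating function in the variables $(Z_1,\hat Z_2)$:
\[
d\cS=(\hat Z_2-Z_2)\,dZ_1+(Z_1-\hat Z_1)\,d\hat Z_2 .
\]
Then $\cS$ is smooth tame, and we must solve $\cS=0$.

Up to sign, the variation of a generating function is the integral of the variation of the Hamiltonian along the orbit. Label orbits by $(Z_1,\hat Z_2)$, and call this label $Z$ again. We obtain
\[
D_f\cS(\mu,f)\dot f\,(Z)=\pm\frac12\int_0^\ell a(s)\,w(s,Z)\,\dot f(s,Y(s,Z))\,ds,
\]
where $Y=y/\rho$ and $w=J/\sqrt{E-q^2}$ are evaluated along the orbit. The functions $Y,w$ on $[0,\ell]\times D_{0.92}$ are smooth tame in $(\mu,f)$, and equal $Y_0,1$ at $(0,0)$. By Lemma \ref{lem:radon}, $D_f\cS$ has a smooth tame family of right inverses.

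By \eqref{eq:PQ}, $\cS(\mu,0)$ is divisible by $\rho^{2N+1}$. Hence
\[
\hat\cS(\mu,f):=\rho^{-2N}\cS(\mu,\rho^{2N}f)=\rho^{-2N}\cS(\mu,0)+\int_0^1D_f\cS(\mu,\lambda\rho^{2N}f)f\,d\lambda
\]
is smooth tame and vanishes at $(0,0)$. Its derivative in $f$ is $D_f\cS(\mu,\rho^{2N}f)$. Theorem \ref{thm:NM}, applied to $(\mu,f)\mapsto(\mu,\hat\cS(\mu,f))$, gives $f_\mu$.
\end{proof}

For small $\rho$ and $0\le t\le\rho^N$, let $g_t=E_tg$, where $E_t$ is the sum of the factor in \eqref{eq:E} and the term \eqref{eq:corr} with $f=\rho^{2N}f_\mu$. Since $c=O(t)$,
\begin{equation}\label{eq:small}
\|E_t-1\|_{C^l}=O(\rho^{N+2-l}),\qquad0\le l\le N.
\end{equation}
Put $U=\partial_t\Psi$. It has the form $U=\rho^4\psi_\mu(y/\rho)$, where
\[
\psi_\mu(x)=\chi(x)\Big[(1-x^2)^2+\sum_{j\ge3}\partial_tc_j\,\rho^{2j-4}x^{2j}\Big].
\]
As $\rho\to0$, $\psi_\mu\to\psi$ smoothly. For small $\rho$ the bracket is positive and decreasing in $|x|$ on the support of $\chi$, so $yU'(y)\le0$. Moreover,
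\begin{equation}\label{eq:Edot}
\partial_tE_t=\pi_*\big(-\Delta U+\rho U+O(\rho^{2N+2})\big),
\end{equation}
with all terms supported in $|y|<\rho$. The first term has integral zero, and the second has integral of order $\rho^6$. So for small $\rho$,
\begin{equation}\label{eq:area}
\frac d{dt}\Area(g_t)>0.
\end{equation}

\subsection{First variation of length}
For a unit speed curve in the tube, define its \emph{amplitude}
\[
\cA=(y^2+\beta^4\dot y^2)^{1/2}.
\]
The function $\cA^2$ is comparable to the squared distance to $\pm\gamma'$ in the unit tangent bundle of the tube. Its quadratic part is invariant under the linearized flow. Hence $|\dot\cA|\le C(\cA^2+|k|)$, where $k$ is the geodesic curvature. Below, $dl$ denotes arclength.

\begin{lemma}\label{lem:sign}
Fix $C_0$, and let $\rho$ be small enough. Let $\sigma$ be a closed curve with $|k|\le C_0\rho^4$, all of whose lifts to the tube have $\cA\ge0.85\rho$ everywhere. Then
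\[
\int_\sigma\pi_*\big(\Delta U-C_0\rho^5\mathbf 1_{\{|y|<\rho\}}\big)\,dl\ge0.
\]
\end{lemma}
\begin{proof}
Let $e$ be a unit tangent field to the level curves of $y$. The curve $r=y\beta(s)$ has curvature $y(\beta''+K\beta)+O(y^2)$ in the direction of increasing $r$. Therefore
\begin{equation}\label{eq:hess}
\Hess y(e,e)=-\beta^{-4}y+O(y^2).
\end{equation}

Call a maximal interval of a lift on which $|y|<\rho$ and $\dot y\ne0$ a \emph{passage}. Where $|y|<\rho$ and $\dot y=0$, we have $|y|\ge0.85\rho$, and \eqref{eq:hess} shows that $|y|$ has a strict local maximum. So the passages cover the part of the lifts in $|y|<\rho$ up to isolated points, and $y$ runs monotonically through zero on each. It suffices to prove the inequality on one passage. Let $A\rho$ be its amplitude at $y=0$.

\emph{Case $0.85\le A\le2$.} As $\rho\to0$, the function $y/\rho$ approaches $\pm A\sin(\vartheta-\vartheta_0)$ in $C^1$, uniformly in $A$, and the passage has bounded length. Also $\Delta U=\rho^2(\beta^{-2}\psi''(y/\rho)+o(1))$. Thus
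\[
\rho^{-2}\int\Delta U\,dl=\int_{-\pi/2}^{\pi/2}\psi''(A\sin\vartheta)\,d\vartheta+o(1),
\]
and \eqref{eq:abel} gives the claim.

\emph{Case $A\ge2$.} As long as $\cA\ge0.9A\rho$ and $|y|<\rho$, we have $|\dot y|\asymp\cA$. This lasts for a length $O(1/A)$, over which $\cA$ changes by a factor $1+O(\rho)$. So the passage crosses the whole band, with $|\dot y|\asymp A\rho$.

Let $\alpha$ be the angle between the curve and $e$, so that $\dot y=|\nabla y|\sin\alpha$. Write $\mathbf n=\nabla y/|\nabla y|$ and $\mathbf h=\Hess y$. If $k=0$, then
\begin{align*}
\frac d{dl}\frac{|\nabla y|^2}{\dot y}
&=\big(2\mathbf h_{\mathbf{nn}}+2\mathbf h_{\mathbf ne}\cot\alpha\big)-\big(\mathbf h_{\mathbf{nn}}+2\mathbf h_{\mathbf ne}\cot\alpha+\mathbf h_{ee}\cot^2\alpha\big)\\
&=\Delta y-\frac{\mathbf h_{ee}}{\sin^2\alpha}.
\end{align*}
In general there is an additional term $O(|k|/\dot y^2)$. Since $\Delta U=U''|\nabla y|^2+U'\Delta y$,
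\begin{equation}\label{eq:identity}
\Delta U=\frac d{dl}\Big(\frac{U'|\nabla y|^2}{\dot y}\Big)+\frac{|\nabla y|^2}{\dot y^2}\,U'\big(\mathbf h_{ee}+O(|k|)\big).
\end{equation}
The first term integrates to zero. By \eqref{eq:hess} and $yU'\le0$, we have $U'\mathbf h_{ee}\ge c|yU'|$. Furthermore $\int|yU'|\,dy=\int U\,dy\asymp\rho^5$, while $\int|kU'|\,dy=O(\rho^8)$. Hence
\[
\int\Delta U\,dl\ge\frac{c\rho^5}{(A\rho)^3},\qquad\text{whereas}\qquad\int C_0\rho^5\,dl\le\frac{C\rho^6}{A\rho}.
\]
The amplitude $A\rho$ is bounded, so the first quantity is the larger for small $\rho$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
The given neighborhood contains a $C^N$-ball about $g_0$ for some $N\ge3$. Choose $g,\gamma$ in this ball by Proposition \ref{prop:flat}. By \eqref{eq:small}, the path $g_t$ lies in the ball for small $\rho$.

Let $\gamma_t$ be the geodesic given by $z_\mu$. It is elliptic and self-intersecting. Since $\partial_t\theta\ne0$, its rotation number is irrational for all but countably many $t$, and we consider only such $t$.

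On $s=0$ we have $\cA/\rho=|Z|+o(1)$ for bounded $Z$. The invariant curves of $Q_\mu$ tend to the circles $|Z|=\mathrm{const}$ as $\rho\to0$. So Proposition \ref{prop:exact} gives:
\begin{itemize}
\item[$(*)$] If a $g_t$-orbit has $\cA\le0.89\rho$ at some point, then $\cA/\rho$ is constant up to $o(1)$ along the whole orbit. Such an orbit is closed only if it is $\gamma_t$.
\end{itemize}

Let $B=\pi(\{|y|\le0.87\rho\})$. For small $\rho$, a $g_t$-geodesic contained in $B$ follows $\gamma$ in the $C^1$ sense. Over one period its lift satisfies $y=\cA\,(\sin(\vartheta+\vartheta_0)+o(1))$, and $|y|\le0.87\rho$ except within $o(1)$ of the double points. Since $\vartheta(\ell)>\pi$, its amplitude is at most $0.88\rho$. By $(*)$ it is $\gamma_t$, which is nondegenerate.

Fix $\rho$ small enough for all of the above. Apply Lemma \ref{lem:path} to $B$, and put $\hat g_t=e^hg_t$. Take $h$ so small that $\hat g_t$ stays in the ball, \eqref{eq:area} holds for $\hat g_t$, and $\|h\|_{C^1}\le\rho^5$.

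A $\hat g_t$-orbit with $\cA<0.85\rho$ at some point stays in the interior of $B$ by $(*)$, so it is a $g_t$-orbit. Thus every $\hat g_t$-geodesic $\sigma\ne\gamma_t$ has $\cA\ge0.85\rho$ on all lifts. Its $g$-curvature is $O(\rho^4)$ by \eqref{eq:small}. Now \eqref{eq:Edot} and Lemma \ref{lem:sign} give
\[
\partial_t\length_{\hat g_t}(\sigma)=\frac12\int_\sigma e^{h/2}E_t^{-1/2}\,\partial_tE_t\,dl\le\frac12\int_\sigma\pi_*\big(-\Delta U+C\rho^5\mathbf 1_{\{|y|<\rho\}}\big)dl\le0.
\]
So for almost every $t$, every $p$, and every $\Gamma$ achieving $\omega_p(\hat g_t)$, the multiplicity $m$ of $\gamma_t$ in $\Gamma$ satisfies
\begin{equation}\label{eq:mult}
\frac d{dt}\omega_p(\hat g_t)\le Cm.
\end{equation}

The functions $\phi_p(t)=p^{-1/2}\frac d{dt}\omega_p(\hat g_t)$ are uniformly bounded. By the Weyl law and \eqref{eq:area}, their integrals over $[0,\rho^N]$ converge to a positive number. Fatou's lemma gives
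\[
\int_0^{\rho^N}\limsup_{n\to\infty}\frac1n\sum_{p\le n}\phi_p(t)\,dt>0.
\]
Choose $t$ at which the integrand is positive, \eqref{eq:mult} holds, and $\theta$ is irrational. Since the $\phi_p(t)$ are bounded, they exceed a positive constant on a set $\mathcal P$ of positive upper density. By \eqref{eq:mult}, the pair $(\hat g_t,\gamma_t)$ has the required property.

All iterates of $\gamma_t$ are nondegenerate. The last assertion of the theorem therefore follows from Lemma \ref{lem:compact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Let $\mathcal E$ be the open set of metrics with an elliptic geodesic. Let $\mathcal U_j$ be the interior of the set of metrics for which, for some $p\ge j$, every configuration achieving $\omega_p$ has a self-intersecting component of multiplicity at least $a_p+1$. Since $a_p=o(\sqrt p)$, Theorem \ref{thm:elliptic} shows that $\mathcal U_j\cap\mathcal E$ is dense in $\mathcal E$. Hence
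\[
\cR\cap\bigcap_j\big(\mathcal U_j\cup(\overline{\mathcal E})^c\big)
\]
is residual. Let $g$ belong to it. If $g\notin\mathcal E$, all its geodesics are hyperbolic because $g$ is bumpy, and Proposition \ref{prop:hyp} gives (a). If $g\in\mathcal E$, then $g$ lies in every $\mathcal U_j$. For the corresponding $p$, Theorem \ref{thm:index} gives
\[
I_0(\Gamma_p)\le I(\Gamma_p)-\big((a_p+1)^2-1\big)\le p-a_p^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:anosov}]
Take the union of the set of Anosov metrics and the $C^2$-interior of the set of metrics satisfying the second alternative. This union is $C^2$-open. By Theorem \ref{thm:known}(e), the bumpy metrics that are Anosov or have an elliptic geodesic are $C^2$-dense. So the union is dense by Theorem \ref{thm:elliptic}. All geodesics of an Anosov metric are hyperbolic, so Theorem \ref{thm:index} gives multiplicity one for them. Surfaces with $\chi(M)\ge0$ carry no Anosov metric; see \cite{CoM}.
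\end{proof}

\section{Appendix}\label{sec:app}
We construct the right inverse used in Proposition \ref{prop:exact}. The parametrix is the usual one for generalized Radon transforms \cite{Bey}; what we need in addition is its tame dependence on the data. Let $a$, $\mathcal F$ and $Y_0$ be as in \S\ref{sec:mult}.

\begin{lemma}\label{lem:radon}
For $(Y,w)$ near $(Y_0,1)$ in $C^\infty([0,\ell]\times D_{0.92})^2$, the operators
\[
\mathsf A:\mathcal F\to C^\infty(D_{0.9}),\qquad\mathsf Af(Z)=\int_0^\ell a(s)w(s,Z)f(s,Y(s,Z))\,ds,
\]
have a smooth tame family of right inverses.
\end{lemma}
\begin{proof}
Let $\zeta$ be a cutoff supported in the interior of $D_{0.92}$ and equal to $1$ on $D_{0.9}$. The function
\[
\Lambda(\varphi)=4\pi^2\sum_{\vartheta(s)\equiv\varphi\bmod\pi}a(s)\beta(s)^2
\]
is smooth and positive. Choose $b\in C_c^\infty((0,\ell))$ equal to $1/\Lambda(\vartheta(s))$ on the support of $a$. For $G\in H^\infty(\R^2)$ put
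\[
\mathsf BG(s,x)=b(s)\iint e^{i\lambda(x-Y(s,Z'))}|\lambda|\,\zeta(Z')G(Z')\,dZ'\,d\lambda.
\]
Up to the factor $2\pi b$, this integrates $\zeta G$ over the level curves of the submersion $Y(s,\cdot)$ and applies $|D_x|$. So it is smooth tame in $(Y,G)$.

Write $Y(s,Z)-Y(s,Z')=\langle\xi_s,Z-Z'\rangle$, where
\[
\xi_s=\int_0^1\nabla Y\big(s,Z'+u(Z-Z')\big)\,du.
\]
This vector is close to $(\cos\vartheta,\sin\vartheta)$, so $\det(\xi_s,\partial_s\xi_s)$ is close to $\beta^{-2}>0$. For an amplitude $\kappa(Z,Z',\omega)$, $\omega\in S^1$, define the oscillatory integral
\[
V_\kappa G(Z)=\frac1{4\pi^2}\iint e^{i\langle\xi,Z-Z'\rangle}\kappa(Z,Z',\xi/|\xi|)\,G(Z')\,dZ'\,d\xi.
\]
The substitution $\xi=\lambda\xi_s$ shows that $\zeta\mathsf{AB}$ has amplitude $\zeta(Z)\,\varsigma\,\zeta(Z')$, where
\[
\varsigma(Z,Z',\omega)=4\pi^2\sum_{s:\ \xi_s\parallel\omega}\frac{a(s)b(s)w(s,Z)}{\det(\xi_s,\partial_s\xi_s)}.
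\]
The function $\varsigma$ is smooth tame in $(Y,w)$, and it equals $1$ at $(Y_0,1)$. Thus
\[
\mathsf T:=\zeta\mathsf{AB}+1-\zeta^2=1+V_\kappa,\qquad\kappa=\zeta(Z)(\varsigma-1)\zeta(Z').
\]

Expand $\kappa$ in a Fourier series in its five variables. Each term gives a product of bounded multiplication operators and a Fourier multiplier of modulus one. Hence $\|V_\kappa\|_{L^2\to L^2}\le C\|\kappa\|_{C^6}$, and $\mathsf T$ is invertible on $L^2$ for $(Y,w)$ near $(Y_0,1)$. Moreover
\[
[\partial_j,V_\kappa]=V_{(\partial_{Z_j}+\partial_{Z'_j})\kappa}.
\]
Difference quotients show that $\mathsf T^{-1}$ preserves each $H^n$. For $v=\mathsf T^{-1}G$, differentiating the equation gives
\[
\|v\|_{H^n}\le C_n\Big(\|G\|_{H^n}+\sum_{j=1}^n\|\kappa\|_{C^{j+6}}\|v\|_{H^{n-j}}\Big).
\]
By induction and interpolation,
\[
\|v\|_{H^n}\le C_n\big(\|G\|_{H^n}+\|\kappa\|_{C^{n+6}}\|G\|_{L^2}\big).
\]
The derivatives of $\mathsf T^{-1}$ in $\kappa$ are products of $\mathsf T^{-1}$ and operators $V_{\dot\kappa}$, so this family is smooth tame.

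Finally, let $\mathsf E:C^\infty(D_{0.9})\to H^\infty(\R^2)$ be a tame extension operator. Since $\zeta=1$ on $D_{0.9}$, the operator $\mathsf B\mathsf T^{-1}\mathsf E$ is the required right inverse.
\end{proof}

\end{document}
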